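\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\ol}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\newenvironment{proof}{\noindent{\em Proof:} }{\hfill$\Box$\medskip}

\title{Periodic orbits in symplectic billiard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that the periodic orbits of all periods in a planar symplectic billiard with piecewise smooth, positively curved boundary form a set of measure zero, provided that almost no boundary point has contact of infinite order with an algebraic curve or with an orbit of a one-parameter projective group. In higher dimensions the same holds if, almost everywhere, the normal is not an algebraic function of the point.
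\end{abstract}

\section{Introduction}

How many periodic orbits can a billiard have? Variational methods give lower bounds, but spectral theory needs an upper bound. Ivrii \cite{ivrii} proved Weyl's two-term asymptotics for the eigenvalues of the Laplacian under the assumption that periodic billiard orbits have measure zero, and conjectured that this assumption always holds. The conjecture was proved for period three by Rychlik \cite{rychlik} and Vorobets \cite{vorobets}, and for period four in the plane by Glutsyuk and Kudryashov \cite{gk}.

A set of periodic orbits of positive measure produces a formal integral manifold of an exterior differential system (EDS) on the space of polygons, see \cite{bz}. For the outer billiard, Genin and Tabachnikov \cite{genin} treated period three, and Tumanov and Zharnitsky \cite{tz} treated period four by prolonging this system. Some orbits of higher period were excluded in \cite{tumanov,sharipova}. These proofs find an obstruction in a few derivatives of the boundary. One cannot expect a fixed number of derivatives to suffice for all periods: in the classical billiard, the return map can be tangent to the identity to arbitrarily high order \cite{callis}.

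In this paper we study the symplectic billiard of Albers and Tabachnikov \cite{at}. Like the outer billiard, it has area as its generating function. Let $\Gamma\subset\R^d$, $d=2n$, be the boundary of a convex body. We assume that $\Gamma$ is piecewise $C^\infty$, with positive Gauss curvature on the smooth pieces, and we disregard orbits through the corners. Let $\nu$ be the outer normal and $J$ the standard complex structure. The map sends a pair $(x,y)\in\Gamma\times\Gamma$ to the pair $(y,z)$ such that $z-x$ is parallel to $J\nu(y)$. The phase space consists of the pairs with $\la J\nu(x),\nu(y)\ra>0$.

Ivrii's conjecture for this system says that periodic orbits have measure zero. Periodic orbits of periods three and four are known to have empty interior, in the plane \cite{at} and in all dimensions \cite{sharipova}. A generic planar table has finitely many orbits of each period \cite{bbg}. We know of no result for all periods under an explicit condition on a non-analytic table.

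Near a smooth point, write $\Gamma$ as a graph $x^d=f(x')$ and replace $f$ by its Taylor series. We call the point, and the resulting formal hypersurface, {\em exceptional} in the following cases.
\begin{itemize}
\item $d=2$: the formal curve is algebraic, or it is tangent to a nonzero infinitesimal projective transformation (a W-curve of Klein and Lie).
\item $d\ge3$: all first derivatives of $f$ are algebraic over the field $\R(x',f)$. This includes algebraic hypersurfaces.
\end{itemize}
Exceptional hypersurfaces form countably many finite-dimensional families, and these do not depend on the period. An analytic piece is exceptional either everywhere or nowhere. Our main result is

\begin{theo}\label{theo:main}
Assume that the exceptional points have measure zero in $\Gamma$. Then the periodic orbits of all periods in the symplectic billiard form a set of measure zero.
\end{theo}

A separate, short argument covers tables made of general algebraic pieces.

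\begin{theo}\label{theo:alg}
Assume that each piece of $\Gamma$ lies on an algebraic hypersurface of degree at least three whose complex projective closure is nonsingular and transversal to the hyperplane at infinity. Then the same conclusion holds.
\end{theo}

These results fall short of the full conjecture, since the remaining exceptional tables are not covered. In Section \ref{sec:special} we show that some exception is unavoidable in any argument that ignores convexity: the EDS has an integral manifold of octagons inscribed in arcs of parabolas.

Theorem \ref{theo:main} follows from Theorem \ref{theo:aux}, which says that no vertex of an orbit is determined algebraically by the jets of the boundary at the preceding vertices. Instead of prolonging the EDS step by step, we consider all prolongations at once, as a differential field. We then use valuations of this field to reach two degenerate orbits, and compare them. Continuing a family of periodic orbits until it degenerates is the idea of \cite{gk,glutsyuk}, and the involution that we use at a tangency is familiar from \cite{melrose}.

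\section{EDS associated with symplectic billiard}

Put $m=d-1$ and write $x=(x',x^d)$. A {\em chain} consists of power series $x_a\in\R[[s_1,\dots,s_{2m}]]^d$, $a\in\mathbb Z$, and formal hypersurfaces $S_a:\ x^d=f_a(x')$, called {\em mirrors}, such that $x_a$ lies on $S_a$ and
\begin{equation}\label{eq:law}
x_{a+1}-x_{a-1}=\mu_a\nu_a,\qquad \nu_a=(-\nabla f_a(x_a'),1).
\end{equation}
We require the following nondegeneracy conditions at $s=0$:
\[
\mu_a\ne0,\qquad c_a:=\la\nu_a,\nu_{a+1}\ra\ne0,\qquad \det f_a''\ne0,
\]
and $(x_a',x_{a+1}')$ is a system of coordinates. Thus a chain is a nondegenerate formal integral manifold of the EDS generated by the forms $\theta_a=\la\nu_a,dx_a\ra$.

\begin{prop}\label{prop:red}
Suppose that the periodic orbits have positive measure, and let $N\subset\Gamma$ have measure zero. Then there is a periodic chain whose mirrors are linear images of the Taylor series of $\Gamma$ at points outside $N$.
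\end{prop}
\begin{proof}
The phase space condition says that each line $xz$ is transversal to $\Gamma$ at both ends. Hence $z\neq x$ and the billiard map $T$ is a local diffeomorphism. In particular, orbits with a vertex in $N$ have measure zero.

For some even $k$, the fixed points of $T^k$ whose orbits avoid $N$ have positive measure. Choose among them a density point. A smooth function that vanishes on a set has zero Taylor series at each density point of that set. Therefore the Taylor series of the vertices form a $k$-periodic sequence. Apply $J$ to the vertices with odd index and to their mirrors. The reflection law then says that $x_{a+1}-x_{a-1}$ is normal to $S_a$ for every $a$. It remains to choose orthogonal coordinates in which no normal is horizontal.
\end{proof}

The next theorem concerns arbitrary chains.

\begin{theo}\label{theo:aux}
Assume that no mirror of a chain is exceptional. Then, for $i<j$, the point $x_j$ is not algebraic over the field generated by $x_i,\dots,x_{j-1}$, by the derivatives of all orders of $f_i,\dots,f_{j-1}$ at these points, and by the coordinates of the line $x_{i-1}x_{i+1}$. In particular, the chain is not periodic.
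\end{theo}

Linear maps preserve exceptional hypersurfaces, so Theorem \ref{theo:main} follows.

\begin{rmk}
Equation (\ref{eq:law}), in any dimension $d\ge2$, also describes billiards in a Minkowski space \cite{gt}. There the even points lie on the table and the odd ones on the dual unit sphere. So Theorem \ref{theo:main} holds for Minkowski billiards when both hypersurfaces have positive curvature and are almost nowhere exceptional.
\end{rmk}

\section{Proof of the theorem \ref{theo:aux}}

\subsection{Fields and contact forms}

We work in an algebraic closure of the fraction field of $\C[[s]]$, and a bar over a field denotes its algebraic closure. The line $\ell_a$ through $x_{a\pm1}$ has the form
\[
\{(q,0)+tv\},\qquad v=(p,1)=\nu_a .
\]
By nondegeneracy, $(q,p)$ is a system of coordinates. We call $\D/\D q^k$ and $\D/\D p^k$ the {\em coordinate derivations} of $\ell_a$. Put
\[
R_a=\ol{\C(q,p)},\qquad K_a=\ol{\C(x_a',\ \D^\alpha f_a(x_a'):|\alpha|\ge0)},\qquad
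B_{ij}=\ol{R_iK_i\cdots K_j}.
\]
Let $F$ be the algebraic closure of the field generated by all $K_a$. Let $\cD$ be the $F$-span of the coordinate derivations. It has dimension $2m$, it does not depend on the line, and its field of constants is $\C$. Let $\cG_a=\{D\in\cD:Dx_a=0\}$.

The field $K_a$ carries the derivations $\D_1,\dots,\D_m$ with respect to $x_a'$, and $D\in\cD$ acts on it as $\sum(Dx_a^k)\D_k$. If $x=x_{a\pm1}=(q,0)+tv$ has normal $\nu$, then
\begin{equation}\label{eq:Dx}
Dx=w-\frac{\la\nu,w\ra}{\la\nu,v\ra}\,v,\qquad w=(Dq+tDp,0).
\end{equation}

By a {\em differential field} we mean an algebraically closed subfield of $F$ that contains some $R_a$ and is stable under the coordinate derivations of $\ell_a$. By (\ref{eq:Dx}), $B_{ij}$ is a differential field containing $R_i,\dots,R_j$. A differential field that contains $x_a$ contains $K_a$. We have to prove that $x_j\notin B_{i,j-1}^{\,d}$.

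We use the Wronskian criterion in the following form \cite[Ch.~II]{kolchin}. A field stable under some derivations is linearly disjoint, over its own constants, from the constants of any extension. For instance,
\begin{equation}\label{eq:disj}
\cG_a\cap\cG_b=0\quad\Longrightarrow\quad K_a\text{ and }K_b\text{ are linearly disjoint over }\C .
\end{equation}
This applies when $b-a$ is $1$ or $2$. In the second case, a derivation that fixes two distinct points of a line fixes the line.

From now on forms are K\"ahler differentials of $F$ over $\C$. Let $\cN_a$ be the $F$-span of the contact forms $d\varphi-\sum\D_k\varphi\,dx_a^k$, $\varphi\in K_a$. We fix a basis of $\cN_a$ defined over $K_a$. The mirrors are not algebraic, so the coordinates of $x_a$ are algebraically independent, and $0\ne\theta_a\in\cN_a$.

The Lie derivative $\nabla_D$ along $D\in\cD$ sends the contact form of $\varphi$ to the sum of the contact forms of $\D_k\varphi$ with coefficients $Dx_a^k$. Hence $\nabla_D$ preserves $\cN_a$ and is $F$-linear in $D$ there. For $D\in\cG_a$ it kills the contact forms defined over $K_a$. Finally, the differentials of the elements of $B_{ij}$ span the direct sum of $\cN_i+\dots+\cN_j$ and the span of $dq,dp$, for any of the lines $\ell_i,\dots,\ell_j$.

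\subsection{Free points}

\begin{lem}\label{lem:free}
Let $A\supset R_b$ be a differential field, let $a=b\pm1$, and suppose that $x=x_a\notin A^d$. Then $A(x)$ and $K_a$ are algebraically independent over $\C(x)$. In particular, $A$ and $K_aR_b$ are algebraically independent over $R_b$, and $\cN_a$ meets the span of $dA$ trivially. Moreover, the elements of $\ol{AK_a}$ killed by $\cG_a$ lie in $K_a$.
\end{lem}
\begin{proof}
The coordinate $t=x^d$ is transcendental over $A$. Extend the coordinate derivations to $A_1=\ol{A(t)}$ so that they kill $t$, and add the derivation $\D_t$ that kills $A$. The common constants are $\C$. Pass from the coordinates $(q,p,t)$ to $(x,p)$. Then $\D_t=\sum v^k\D/\D x^k$, and the derivations $\D/\D p^k$ at fixed $x$ span $\cG_a$. Let $\Phi\subset A_1$ be the field of constants of $\cG_a$. It is stable under $\D/\D x^k$, and $p$ is algebraically independent over it.

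We claim that $\Phi=\ol{\C(x)}$. Let $\varphi\in\Phi$, and let $\hat\varphi\in\Phi[[\xi^1,\dots,\xi^d]]$ be its Taylor series with respect to $x$. Since $\varphi$ is algebraic over $A(t)$ and $\D_tA=0$, the series $\hat\varphi(\tau v)$ is algebraic over $A_1(\tau)$. Its coefficients lie in $\Phi(p)$, so it is algebraic over $\Phi(p,\tau)$. The substitution $\xi=\tau v$ is injective and identifies this field with $\Phi(\xi)$. Therefore the Taylor series of finitely many monomials $x^\alpha\varphi^l$ are linearly dependent over $\Phi$. By the Wronskian criterion, the monomials are dependent over $\C$. This proves the claim.

Thus $A_1$ is linearly disjoint over $\ol{\C(x)}$ from the field of all constants of $\cG_a$, which contains $K_a$. All the assertions follow.
\end{proof}

\subsection{Valuations}

Let an algebraically closed field $E$ have a transcendence basis $Y\cup\{\eps\}$ over $\C$. Embed $E$ in the field of Puiseux series in $\eps$ over $\ol{\C(Y)}$. We call the resulting absolute value, with $|\eps|<1$, a {\em Gauss valuation with parameter} $\eps$. An element $\varphi$ is {\em integral} if $|\varphi|\le1$ and a {\em unit} if $|\varphi|=1$. The residue of an integral element is denoted by $\bar\varphi$. The norm of a vector is the largest absolute value of its coordinates.

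Each derivation is $D=\sum(Dy)\D_y+(D\eps)\D_\eps$, where the $\D_y$ act on the coefficients. So if $|Dy|\le1$ for $y\in Y$ and $|D\eps|\le|\eps|$, then $D$ does not increase absolute values, and it acts on the residue field.

We call $D$ {\em transversal} if $|D\eps|\ge1$ and $|Dy|\le|D\eps|$ for all $y\in Y$. In this case $|D\varphi|=|\varphi||D\eps|/|\eps|>|\varphi|$ whenever $|\varphi|\ne0,1$. Applying this to the largest coordinate of a vector $h$, we get
\begin{equation}\label{eq:unit}
D\text{ transversal},\quad h\ne0,\quad |Dh|\le|h|\qquad\Longrightarrow\qquad|h|=1 .
\end{equation}

\subsection{Tangency to a mirror}\label{sec:fold}

Let $R=R_{j-1}$, and let $A\supset R$ be a differential field with $x_j\notin A^d$. Write
\[
x_j=(q,0)+tv,\qquad c=c_{j-1}=\nu_j'\cdot p+1,\qquad E=\ol{AK_j}.
\]
The variables $p$ are algebraically independent over $K_j$, and $\ol{K_jR}=\ol{K_j(p)}$. Let $Y$ consist of a transcendence basis of $K_j$, of $p^2,\dots,p^m$, and of a transcendence basis $Z$ of $A$ over $R$. By Lemma \ref{lem:free}, $Y\cup\{c\}$ is a transcendence basis of $E$. Let $u$ be the Gauss valuation with parameter $c$. Geometrically, it makes the line tangent to $S_j$ at $x_j$.

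The valuation $u$ is trivial on $K_j$. The element $p\cdot f_j''p$ is a unit, because a nonzero quadratic form cannot vanish on the hyperplane $\nu_j'\cdot p=-1$.

The valuation is also trivial on $R$, and hence on $A$. Indeed, consider the integral derivations of $K_j(p)$ that kill $c$. For these, $Dx_j$ is arbitrary, and $Dp$ is subject to one linear equation. For $D=\sum p^k\D_k$ on $K_j$ we have $Dx_j\equiv v$, and the equation reads $\nu_j'\cdot Dp=p\cdot f_j''p$, where the right side is a unit. So the residues of $Dq,Dp$ are arbitrary, and $\bar q,\bar p$ are algebraically independent.

\begin{lem}\label{lem:fold}
Let $M\subset E$ be a differential field such that $M\cap A$ contains some $R_b$. If $u$ is trivial on $M$, then $\ol{AM}\ne E$.
\end{lem}
\begin{proof}
The idea is that a nearly tangent line meets the mirror at a second point, and this point is transcendental.

Put $D=\D/\D q^1$. By (\ref{eq:Dx}), $Dx_j$ and $Dc$ have simple poles. Consider the Laurent series field in $c$ over $\ol{K_j(p^2,\dots,p^m)}$. On it the derivation $D/Dc$ is integral and sends $c$ to $1$. By Taylor's formula its kernel $k$ is a coefficient field. There is a series $\zeta$ of order two with $D\zeta=1$. Thus $\ol{K_j(p)}$ lies in the field $P$ of Puiseux series in $\zeta$ over $k$, and $D=\D_\zeta$ there. The other coordinate derivations commute with $D$, so they preserve $k$ and send $\zeta$ into $k$.

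We have $q,p\in(k+\C\zeta)^m$. Since $u$ is trivial on $R$, Hensel's lemma gives $R\subset k[[\zeta]]$. Now adjoin $Z$ to the coefficients. Then $E$ lies in the field of Puiseux series over $k'=\ol{k(Z)}$, and
\[
A\subset k'[[\zeta]],\qquad D=\D_\zeta+\sum_{z\in Z}(Dz)\D_z .
\]
Let $\sigma$ be the automorphism $\zeta^e\mapsto\exp(2\pi\sqrt{-1}\,e)\zeta^e$ over $k'$.

The derivation $D$ lowers the least non-integer exponent of a series by one. So an element whose $D$-derivatives are all integral is fixed by $\sigma$. The ring generated by $A$ and $M$ is integral and stable under $D$. Hence it is fixed by $\sigma$.

Suppose that $\ol{AM}=E$. Then $\sigma E=E$, so the point $\tilde x=\sigma x_j$ is algebraic over $K_j(p,Z)$. Its coordinates lie in $P$, and $Z$ is algebraically independent over $P$. So $\tilde x$ is algebraic over $K_j(p)$. Consequently its $m+1$ coordinates are algebraically dependent over $K_j$.

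On the other hand, $\tilde x=x_j+\kappa v$, and $\kappa\ne0$ because $Dx_j$ has a pole. For $D'\in\cG_j$ we get $D'\tilde x=\kappa D'v+(D'\kappa)v$. So $\cG_j$ moves $\tilde x$ with rank $m$. Since $\sigma$ commutes on $P$ with the coordinate derivations, suitable $P$-linear combinations of elements of $\cG_j$ induce on $\sigma K_j$ the derivations $\sigma\D_k\sigma^{-1}$. These combinations kill $K_j$. By the Wronskian criterion, $K_j$ and $\sigma K_j$ are linearly disjoint over $\C$. Thus the coordinates of $\tilde x$, and therefore those of $x_j$, are dependent over $\C$. But $S_j$ is not algebraic.
\end{proof}

\subsection{The shortest dependent segment}

Suppose that Theorem \ref{theo:aux} fails, and choose $i<j$ with $x_j\in B_{i,j-1}^{\,d}$ and $j-i$ minimal. By (\ref{eq:disj}), $j\ge i+2$. By minimality and Lemma \ref{lem:free}, the sums
\[
\cN_i+\dots+\cN_{j-1},\qquad \cN_{i+1}+\dots+\cN_j
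\]
are direct, and the second is contained in the first. Put $A=B_{i+1,j-1}$. Then neither $x_i$ nor $x_j$ lies in $A^d$.

The space $\cN_i$ meets the second sum nontrivially. By Lemma \ref{lem:free}, $x_i$ must lie in $B_{i+1,j}^{\,d}$. Therefore
\[
E:=B_{ij}=\ol{AK_i}=\ol{AK_j}.
\]
We equip $E$ with the valuation $u$ of Section \ref{sec:fold}. For $i\le b<j$, let $\pi_b:\cN_j\to\cN_b$ be the projections. They are defined over $E$ and commute with every $\nabla_D$.

The derivation
\[
X=\frac1{\nu_j^1}\Big(\frac{\D}{\D p^1}-t\frac{\D}{\D q^1}\Big)\in\cG_j
\]
satisfies $Xc=1$ and sends $A$ to integral elements. So it is transversal. Let $\eta\in\cN_j$ be defined over $K_j$, and let $b>i$. Then $\nabla_X\pi_b\eta=0$, and the matrix of $\nabla_X$ in the basis of $\cN_b$ is integral. By (\ref{eq:unit}),
\begin{equation}\label{eq:01}
\pi_b\eta=0\qquad\text{or}\qquad|\pi_b\eta|=1 .
\end{equation}

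Let $\delta$ be a derivation of $A$ over $R_{i+1}$. It should be thought of as a deformation of the intermediate mirrors. Such derivations are dual to $\cN_{i+1}\oplus\dots\oplus\cN_{j-1}$. By Lemma \ref{lem:free}, we can extend $\delta$ to $E$ so that it kills $K_i$.

\begin{lem}\label{lem:res}
The element $\theta_j(\delta)$ is integral and has the same residue as $\nu_j'\cdot(\delta q+t\,\delta p)$.
\end{lem}
\begin{proof}
By (\ref{eq:01}), $\eta(\delta)$ is integral for every contact form $\eta$ defined over $K_j$. We have
\[
\theta_j(\delta)=\nu_j'\cdot(\delta q+t\,\delta p)+c\,\delta t .
\]
So $c\,\delta t$ is integral, and we must show that it is not a unit.

Suppose it is. Then $\delta x_j=(\delta t)v+O(1)$, where $O(1)$ denotes integral terms. It follows that $|\delta\varphi|\le|c|^{-1}$ for $\varphi\in K_j$, and that $\delta c=-(p\cdot f_j''p)\,\delta t+O(1)$. Thus $\delta$ is transversal. By (\ref{eq:unit}), $u$ is trivial on its kernel, which contains $M=\ol{K_iR_{i+1}}$. Since $\ol{AM}=E$, this contradicts Lemma \ref{lem:fold}.
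\end{proof}

If $j=i+2$, then $\delta q=\delta p=0$. Lemma \ref{lem:res} and (\ref{eq:01}) give $\pi_{i+1}\theta_j=0$, that is, $\theta_j\in\cN_i$. This contradicts (\ref{eq:disj}). Hence $j\ge i+3$.

\subsection{Dependence on the adjacent mirror}

We use the abbreviations
\[
a=j-1,\qquad y=x_{j-2},\qquad \nu=\nu_{j-2},\qquad \gamma=c_{j-2}=\la\nu,v\ra,\qquad \mu=\mu_a=t-y^d .
\]
Put $g=\pi_a\theta_j$. Let $\vartheta=dp+f_a''\,dx_a'$ be the vector of contact forms of $p=\nu_a'$.

Take $\delta$ that annihilates $\cN_b$ for $i<b<a$. It kills $B_{i+1,j-2}$, so it fixes the point $y$ and the line $\ell_{j-2}$. The first fact gives $\delta q+t\,\delta p=\mu\,\delta p$. The second gives $\delta x_a=\theta_a(\delta)\nu/\gamma$. Lemma \ref{lem:res} now yields
\begin{equation}\label{eq:g}
\bar g=\mu\ \nu_j'\cdot\Big(\vartheta-\frac{f_a''\nu'}{\gamma}\,\theta_a\Big).
\end{equation}
Here we identify $A$ and $K_j$ with their images in the residue field.

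Let $A'\subset E'$ be the residue fields of $B_{j-1,j}\subset B_{j-2,j}$. Let $Y'$ be a transcendence basis of $K_{j-2}$ over $\C(y)$. By Lemma \ref{lem:free}, $y^d$ and $Y'$ can be included in the basis $Z$ used to define $u$, after a basis of $B_{j-1,j-1}$ over $R$. So $Y'\cup\{\mu\}$ is a transcendence basis of $E'$ over $A'$.

Let $\D_k'\in\cG_a$ be the derivations that induce $\D_1,\dots,\D_m$ on $K_j$, and put
\[
\Delta_k=\D_k'-(\D_k'c)X .
\]
These derivations kill $c$, and they are combinations of coordinate derivations with integral coefficients in $B_{j-1,j}$. Hence they act on $A'$ and on $E'$. The vectors $\Delta_kx_j$ span the tangent space of $S_j$.

\begin{lem}\label{lem:nonzero}
$g\ne0$.
\end{lem}
\begin{proof}
Suppose that $\bar g=0$, and let first $d\ge3$. The combinations of the $\D'_k$ that kill $c$ also kill $K_a$, and they move $\nu_j'$ with rank $m-1$. So in the residue field $\nu_j'$ is a generic point, over $K_a$, of the hyperplane $\nu_j'\cdot p=-1$. This hyperplane spans the whole space, and by (\ref{eq:g}) $\nu_j'\cdot\vartheta$ is a multiple of $\theta_a$. Hence all components of $\vartheta$ are multiples of $\theta_a$. Then $d\nu_a$ lies in the span of $dx_a$. So $\nu_a$ is algebraic over $\C(x_a)$, and $S_a$ is exceptional.

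Let $d=2$. Then (\ref{eq:g}) shows that $\nu'/(\nu'p+1)$ lies in $K_a$. So $\nu'\in\ol{K_aR}$, and by Lemma \ref{lem:free}, $\nu'\in R$. The derivation $\D/\D p-y^d\,\D/\D q$ kills $\nu'$, and $y^d\notin R$. Hence $\nu'$ is constant, which contradicts $f_{j-2}''\ne0$.
\end{proof}

\begin{lem}\label{lem:norm}
Let $u'$ be a Gauss valuation on $E'$ that is trivial on $A'$. If some $\Delta_k$ is transversal for $u'$, then $\bar g$ has norm one.
\end{lem}
\begin{proof}
Consider all iterated Lie derivatives of $g$ along the $\D_k'$. They are images under $\pi_a$ of forms defined over $K_j$, so they are killed by $\nabla_D$ for $D\in\cG_j$. In particular, on them $\nabla_{\D'_k}=\nabla_{\Delta_k}$.

Since $\D_k'\in\cG_a$, these Lie derivatives act only on the coefficients of $g$. Therefore they span a space of finite dimension. Choose among them a basis $g_1=g,g_2,\dots,g_r$. Then
\begin{equation}\label{eq:sys}
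\nabla_{\Delta_k}g_l=\sum_e\Gamma_{kle}\,g_e .
\end{equation}
The coefficients $\Gamma_{kle}\in E$ are killed by $\cG_j$. So they lie in $K_j$, by Lemma \ref{lem:free}.

Put $w=g_1\wedge\dots\wedge g_r$. Since $\nabla_Xw=0$, we have $|w|=1$ for $u$ by (\ref{eq:unit}). Also $|g_l|=1$ by (\ref{eq:01}). The residues $\bar g_l$ are obtained from $\bar g$ by iterating the $\nabla_{\Delta_k}$. So they are defined over $E'$ and satisfy (\ref{eq:sys}).

Thus the nonzero vectors $(\bar g_1,\dots,\bar g_r)$ and $\bar w$ satisfy linear differential equations along $\Delta_k$ with coefficients in $A'$. By (\ref{eq:unit}), both have norm one for $u'$. This forces each $\bar g_l$ to have norm one.
\end{proof}

\subsection{Crossing of two mirrors}\label{sec:cross}

Let $u'$ be a Gauss valuation on $E'$ with parameter $\mu$, trivial on $A'(Y')$. The residue of $y$ is $x_j$, whose coordinates are algebraically independent. So $u'$ is trivial on $K_{j-2}$. Assume that
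\begin{equation}\label{eq:cross}
\text{the residue of $\nu$ is different from $\nu_j$.}
\end{equation}

We first check that $\gamma$ is a unit. The residue of $\nu$ is algebraic over $K_j(Y')$. Over this field, $p$ is a generic point of the hyperplane $\nu_j'\cdot p=-1$. By (\ref{eq:cross}), it does not lie on the hyperplane defined by the residue of $\nu'$.

Next, apply $\Delta_k$ to $y=x_j-\mu v$ and use $\la\nu,\Delta_ky\ra=0$. We obtain
\[
\gamma\,\Delta_k\mu=\la\nu,\Delta_kx_j\ra+O(\mu).
\]
By (\ref{eq:cross}), the right side is a unit for some $k$. For this $k$, the element $\Delta_k\mu$ is a unit and $\Delta_ky$ is integral. So $\Delta_k$ is transversal, and Lemma \ref{lem:norm} gives $|\bar g|=1$. But (\ref{eq:g}) gives $|\bar g|\le|\mu|<1$, a contradiction.

If $\nu$ is not algebraic over $\C(y)$, we can include one of its coordinates in $Y'$, and then (\ref{eq:cross}) holds. This proves the theorem for $d\ge3$.

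\subsection{Degenerate case: $d=2$ and $\nu$ is algebraic over $\C(y)$}

Suppose first that $\nu'$ has degree at least two over $\C(y)$. By Bertini's theorem, its minimal polynomial remains irreducible on the generic line, that is, over $A'(\mu)$. At the generic point $x_j$ of the plane its roots are distinct. We can choose $u'$ so that the residue of $\nu'$ is any of these roots. Hence (\ref{eq:cross}) can be satisfied.

It remains to consider the case when $\nu'\in\C(y)$ and (\ref{eq:cross}) fails. Then $S_{j-2}$ is a leaf of an algebraic foliation of the plane, and the generic line $(\bar q,\bar p)$ is tangent to this foliation at $x_j$. The degree of the foliation is the number of its tangency points with a generic line. These points are finite and simple, and they are generic points of the plane. A foliation of degree at most one is generated by a projective vector field. Since $S_{j-2}$ is not a W-curve, there is a second tangency point $y^d=t_1$, with $t_1\in A'$ and $t_1\ne t$.

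Take for $u'$ the Gauss valuation with parameter $y^d-t_1$, trivial on $A'$. Now $|\gamma|<1$, while $\mu$ and $\nu'$ are units. By (\ref{eq:g}), $|\bar g|>1$.

Put $\Delta=\Delta_1$. Since $\Delta c=0$ and $\Delta\nu_j'\ne0$, we have $\Delta p\ne0$ in $A'$. Since $\Delta x_j$ is integral for $u$, formula (\ref{eq:Dx}) gives $\Delta q=-t\,\Delta p$ in $A'$. Applying (\ref{eq:Dx}) to $y$, we get
\[
\Delta y^d=\frac{\mu\,\nu'\,\Delta p}{\gamma},
\]
which has a pole. So $\Delta$ is transversal for $u'$, and $|\bar g|>1$ contradicts Lemma \ref{lem:norm}. This completes the proof of Theorem \ref{theo:aux}.

\subsection{Special solutions}\label{sec:special}

Theorem \ref{theo:aux} is false without a condition on the mirrors. The commuting confocal conics in \cite{glutsyuk} give examples from the classical billiard. Here is a different one.

Multiply and divide vectors in $\R^2$ coordinatewise, and put $\Lambda(x)=(x^1)^2/x^2$. This function is multiplicative. Its level curves are parabolas, with normal $(2,-1)/x$. For $0<|I|<1/8$, the line $x^1+2x^2=I$ crosses the parabola $\Lambda=1$ at two points $w,\tilde w$, and the parabola $\Lambda=-1$ at two points $z,\tilde z$. By Vieta's formulas,
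\[
w\tilde w=(-I/2,\ I^2/4),\qquad z\tilde z=(I/2,\ I^2/4).
\]
Let $u_0,u_1,\dots$ be the periodic sequence $w,z,\tilde w,\tilde z,\dots$. Take any $x_0$ with $\Lambda(x_0)=1$, and define $x_{a+1}=u_a/x_a$.

Each $x_a$ lies on one of the parabolas $\Lambda=\pm1$, which does not depend on $x_0$ or $I$. The vector $x_{a+1}-x_{a-1}=(u_a-u_{a-1})/x_a$ is nonzero and normal to that parabola. Finally,
\[
x_8=x_0\,(z\tilde z)^2/(w\tilde w)^2=x_0 .
\]
Up to normalization, $c_a$ is the derivative of $\log|\Lambda|$ along the line at $u_a$, so it is not zero. Varying $x_0$ and $I$, we obtain a two-parameter family of closed octagons that satisfies all the nondegeneracy conditions.

These arcs do not come from a convex table. With outer normals, $c_0$ and $c_2$ have opposite signs, while in a convex table they have the same sign. So a proof of the full conjecture must use convexity, and not only the EDS.

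\section{Proof of the theorem \ref{theo:alg}}

Suppose the contrary. Proposition \ref{prop:red} gives a periodic chain whose mirrors lie on hypersurfaces $P_a=0$ of degrees $n_a\ge3$. By assumption, the homogenized derivatives $\D P_a/\D x^k$ have no common zero on the projective closure of $P_a=0$.

The field $F$ now has transcendence degree $2m$. Choose an algebraically closed subfield $k$ of transcendence degree $2m-1$ that contains $x_1$ but not $x_2$. Then $k(x_a:a\in\mathbb Z)$ is the function field of a complete nonsingular curve over $k$.

Let $h_a$ be the degree of the map $(1:x_a)$ from this curve to projective space. Since the derivatives of $P_a$ have no common zero, the map $[\nabla P_a(x_a)]$ has degree $(n_a-1)h_a$. By (\ref{eq:law}) it equals the map $[x_{a+1}-x_{a-1}]$, whose degree is at most $h_{a-1}+h_{a+1}$. Hence
\[
2h_a\le h_{a-1}+h_{a+1}.
\]
A periodic convex sequence is constant. But $h_1=0$ and $h_2>0$, a contradiction. \hfill$\Box$

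\end{document}
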